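\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shB}{\mathcal{B}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shI}{\mathcal{I}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shQ}{\mathcal{Q}}
\newcommand{\shR}{\mathcal{R}}
\newcommand{\shT}{\mathcal{T}}
\newcommand{\shV}{\mathcal{V}}
\newcommand{\shW}{\mathcal{W}}
\newcommand{\shHom}{\mathcal{H}\!\text{\textit{om}}}
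\newcommand{\shEnd}{\mathcal{E}\!\text{\textit{nd}}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Rank two bundles and Azumaya algebras]
{Rank two bundles and Azumaya algebras on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I show that a separated log terminal threefold of characteristic zero or
$p>5$, projective or not, is covered by affine nonvanishing loci of
sections of rank two vector bundles. Hence it is the quotient of a
quasiaffine scheme by a product of copies of $\SL_2$. Its Brauer group
equals its cohomological Brauer group. The proofs work over every field,
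for normal Cohen--Macaulay threefolds with finitely generated divisorial
algebras on all small modifications.
\end{abstract}

\maketitle

\section*{Introduction}

Grothendieck \cite{GB} asked whether the group $\Br(X)$ of classes of
Azumaya algebras on a scheme $X$ exhausts the torsion subgroup
$\Br'(X)\subset H^2(X,\GG_m)$. This is a problem of constructing twisted
vector bundles. Its untwisted companion is Totaro's question \cite{Totaro}
whether $X$ has the \emph{resolution property}, that is, whether each
coherent sheaf is a quotient of a vector bundle. Both become hard when
line bundles are scarce.

The published results closest to this paper are the following.
\begin{enumerate}
\item
$\Br(X)=\Br'(X)$ holds if there is an ample line bundle (Gabber; see de
Jong \cite{deJong}).
\item
It holds for separated geometrically normal surfaces (Schr\"oer
\cite{Schroeer}), for all separated algebraic surfaces, and for
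contractions of finitely many curves in quasiprojective varieties (Mathur
\cite{Mathur}).
\item
The resolution property holds for separated algebraic surfaces (Schr\"oer
and Vezzosi \cite{SV}, Gross \cite{Gross}), and for varieties away from
codimension three (Mathur and Schr\"oer \cite{MS}).
\item
Proper toric threefolds over infinite fields carry nonfree vector bundles
of rank three (Perling and Schr\"oer \cite{PS}).
\end{enumerate}

\noindent
See \cite{GHM} for abelian torsors and a recent account of the problem.
Here I treat dimension three, for the singularities of the minimal model
program. Throughout, a \emph{threefold} is an integral separated
3-dimensional scheme of finite type over a field $k$.

\begin{maintheorem}
Let $X$ be a log terminal threefold over an algebraically closed field of
characteristic zero or $p>5$. Then there are rank two vector bundles
$\shV_1,\ldots,\shV_n$ with trivial determinant, and sections
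$\sigma_i\in\Gamma(X,\shV_i)$ whose nonvanishing loci form an affine open
covering of $X$. Moreover, $\Br(X)=\Br'(X)$.
\end{maintheorem}

Such a threefold may be proper with trivial Picard group, so rank two is
optimal. The $\shV_i$ take over the role of an ample family: their tensor
powers generate all coherent sheaves, and their common frame bundle is
quasiaffine. All I use about the singularities is that they are
Cohen--Macaulay and that certain divisorial algebras are finitely
generated. The precise statements, over arbitrary fields, are Theorems
\ref{covering} and \ref{equal}. Finite generation is essential to the
method, and I do not settle either question for arbitrary normal
threefolds or in higher dimensions.

Part of the construction applies to algebraic spaces:

\begin{maintheorem}
Over the same fields, each proper log terminal algebraic space of
dimension three carries infinitely many vector bundles of rank two with
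trivial determinant.
\end{maintheorem}

The paper is divided into five sections. Section \ref{vanishing} contains
a vanishing result for $H^2$, which globalizes extensions given on
punctured local schemes. This way of passing from local to global goes
back to Serre, and was used for normal surfaces in \cite{SV}. In Section
\ref{rank two}, I apply it to Koszul sequences on small modifications.
Section \ref{families} constructs twisted bundles in the presence of an
ample family. In Section \ref{descent}, elementary transformations bring
them down from a small modification to $X$, in the spirit of
\cite{Schroeer}. The last section deals with algebraic spaces.

\section{Birationally ample divisors}
\label{vanishing}

In this section we single out the Weil divisors that will replace ample
line bundles. Let $X$ be a normal threefold. Using Nagata's Theorem, we
fix a normal compactification $X\subset\bar X$. If $g:Y\ra\bar X$ is a
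birational morphism from a projective threefold, then $g$ is an
isomorphism outside a closed subset $Z\subset\bar X$ of dimension $\leq 1$.

\begin{definition}
A Weil divisor $H$ on $\bar X$ is \emph{birationally ample} if for some
such $g$ and $Z$ there is an ample line bundle $\shA$ on $Y$ that is
isomorphic to $\O(H)$ over $\bar X-Z$.
\end{definition}

Sums of birationally ample divisors are birationally ample: Given
$(Y_1,\shA_1)$ and $(Y_2,\shA_2)$, restrict $\shA_1\boxtimes\shA_2$ to the
closure of the graph of $Y_1\dashrightarrow Y_2$. There is a good supply
of such divisors:

\begin{lemma}
\label{supply}
Each $x\in X$ has an affine open neighborhood $U\subset X$ of the form
$U=\bar X-\Supp(H)$, with $H$ effective and birationally ample.
\end{lemma}

\proof
Choose an affine open neighborhood $U_0\subset X$ of $x$. By the strong
form of Chow's Lemma (\cite{RG} Cor.\ 5.7.14), we find $g:Y\ra\bar X$ as
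above that is an isomorphism over $U_0$. Some ample line bundle on $Y$ has
a section $s$ vanishing on $Y-U_0$ but not at $x$. Then $U=Y_s\subset U_0$
is affine. Let $H$ be the closure in $\bar X$ of the divisor of $s$ on
$\bar X-Z$. The complement of the affine open subset $U\subset\bar X$ has
pure codimension one (\cite{EGAIV} Cor.\ 21.12.7), so it equals
$\Supp(H)$.
\qed

\medskip
The next fact is a version, for Weil divisors, of the familiar principle
that a line bundle which is ample away from a curve has no higher
cohomology beyond degree one, asymptotically (compare \cite{Kuronya}).

\begin{lemma}
\label{H2}
Let $H$ be birationally ample, and $\shN$ a coherent sheaf on $\bar X$.
Then $H^2(\bar X,\shN\otimes\O(mH))=0$ for all $m\gg0$.
\end{lemma}

\proof
The reflexive hull of $g_*(\shA^m)$ is $\O(mH)$. So we have maps
$$
\shN\otimes\O(mH)\stackrel{u}{\longleftarrow}\shN\otimes g_*(\shA^m)
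\stackrel{v}{\lra} g_*(g^*\shN\otimes\shA^m),
$$
whose kernels and cokernels are supported by $Z$, and therefore have no
cohomology in degrees $\geq2$. For $m\gg0$, the sheaf on the right has no
higher cohomology, by Serre vanishing and the Leray spectral sequence.
Moreover, $v$ is surjective for $m\gg0$. To see this, choose surjections
$\O^{\oplus n}\ra\shN$ over the members of a finite affine covering, and
apply relative Serre vanishing to the kernels of
$\O^{\oplus n}_Y\ra g^*\shN$. It follows that $H^2$ vanishes for the sheaf
in the middle, then for the image of $u$, and finally for the sheaf on the
left.
\qed

\medskip
For a closed point $x\in X$, set $S_x=\Spec(\O^h_{X,x})$, and let
$S_x^\circ\subset S_x$ be the complement of the closed point.

\begin{proposition}
\label{globalize}
Let $T\subset X$ be a finite set of closed points, $H$ a birationally
ample divisor that is Cartier on $X-T$, and $\shN$ a vector bundle on
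$X-T$. For all $m\gg0$, the restriction map
$$
H^1(X-T,\shN(mH))\lra\bigoplus_{x\in T}H^1(S^\circ_x,\shN(mH))
$$
is surjective.
\end{proposition}

\proof
Extend $\shN$ to a coherent sheaf on $\bar X$, and set
$\shF=\shN\otimes\O(mH)$. Henselization does not change local cohomology
at a closed point, so the group on the right is $H^2_T(\bar X,\shF)$. In
the exact sequence
$$
H^1(\bar X-T,\shF)\lra H^2_T(\bar X,\shF)\lra H^2(\bar X,\shF),
$$
the last term vanishes by Lemma \ref{H2}, and the first map factors over
$H^1(X-T,\shF)$.
\qed

\section{Rank two bundles via small modifications}
\label{rank two}

Our aim in this section is to cover $X$ by affine nonvanishing loci. A
\emph{small modification} of a normal threefold $X$ is a proper birational
morphism $f:X'\ra X$ from a normal threefold that contracts no divisor and
has a relatively ample line bundle. It is an isomorphism outside a finite
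set of closed points, and its fibers have dimension $\leq1$. We identify
Weil divisors on $X$ and $X'$.

Suppose $D$ is a Weil divisor whose \emph{divisorial algebra}
$\bigoplus_{m\geq0}\O_X(mD)$ is of finite type over $\O_X$. Then the
homogeneous spectrum of this algebra is a small modification, on which $D$
is $\QQ$-Cartier and relatively ample (\cite{KM} Lemma 6.2).

\begin{definition}
A normal threefold is \emph{admissible} if all divisorial algebras on all
of its small modifications, including the identity, are of finite type.
\end{definition}

\begin{remark}
\label{examples}
Normal $\QQ$-factorial threefolds are admissible, for they have no
nontrivial small modifications. Toric threefolds are admissible by Gordan's
Lemma, and they are Cohen--Macaulay.

Now let $k$ be algebraically closed of characteristic zero or $p>5$. I
call $X$ \emph{log terminal} if locally there is an effective
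$\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is Kawamata log terminal.
Such threefolds are Cohen--Macaulay (\cite{KM} Thm.\ 5.22 and \cite{ABL}).
They are admissible, too. Indeed, the property passes to small
modifications, and finite generation is local, so we may take $X$ affine
and $D$ effective. On a small $\QQ$-factorialization, the boundary
$\Delta+\epsilon D$ is Kawamata log terminal for small rational
$\epsilon>0$. Its log canonical algebra over $X$ is of finite type
(\cite{BCHM} Thm.\ 1.2 and Cor.\ 1.4.3, \cite{Birkar} Thms.\ 1.3 and 1.6),
and locally shares a Veronese subalgebra with the divisorial algebra of
$D$.
\end{remark}

The basic observation is that an ample line bundle on a curve has a power
generated by two sections. On a small modification, this expresses a free
sheaf as an extension of two divisorial sheaves.

\begin{proposition}
\label{bundle}
Let $X$ be a normal threefold, and $H$ a birationally ample divisor such
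that $\bigoplus_{m\geq 0}\O_X(-mH)$ is of finite type. Then the set
$T\subset X$ where $H$ is not $\QQ$-Cartier is finite. For all
sufficiently large and divisible $m$, there is a rank two vector bundle
$\shV$ on $X$ with trivial determinant, and an exact sequence on $X-T$
\begin{equation}
\label{extension}
0\lra\O(mH)\lra\shV\lra\O(-mH)\lra0.
\end{equation}
\end{proposition}

\proof
Let $X'\ra X$ be the small modification on which $-H$ is relatively ample.
It fails to be an isomorphism precisely over $T$, so this set is finite.
Passing to a multiple, we may assume that $\shM=\O_{X'}(-H)$ is
invertible.

Fix $x\in T$, and let $C$ be the closed fiber of $S'=X'\times_XS_x$. Since
$\shM$ is ample on $S'$, some power has a section $a$ that is nonzero at
the generic points of $C$. Its zeros on $C$ are finite in number, so some
power has a section $b$ that vanishes at none of them. By properness, $a$
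and $b$ have no common zero on $S'$. Raising them to suitable powers, we
obtain surjections $\O_{S'}^{\oplus2}\ra\shM^m$ for all sufficiently
divisible $m$. Over $S_x^\circ\subset S'$, this gives exact sequences
$$
0\lra\O(mH)\lra\O^{\oplus2}\lra\O(-mH)\lra0,
$$
with classes $\xi_x\in H^1(S^\circ_x,\O(2mH))$.

For $m$ large, Proposition \ref{globalize} provides a class in
$H^1(X-T,\O(2mH))$ inducing all $\xi_x$. It defines an extension
(\ref{extension}) whose middle term is free on each $S_x^\circ$. Take its
direct image on $X$. Direct images commute with the flat base change
$S_x\ra X$, and $S_x$ is normal, so the result is locally free. Its
determinant is trivial on $X-T$, hence on $X$.
\qed

\begin{theorem}
\label{covering}
Let $X$ be an admissible threefold. Then there are rank two vector bundles
$\shV_1,\ldots,\shV_n$ with trivial determinant and sections
$\sigma_i\in\Gamma(X,\shV_i)$ with the following properties.
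\begin{enumerate}
\item
The nonvanishing loci of the $\sigma_i$ are affine and cover $X$.
\item
Each coherent sheaf is a quotient of a finite sum of tensor powers
$\shV_i^{\otimes e}$.
\item
The $(\SL_2)^n$-torsor $W\ra X$ of frames in the $\shV_i$ is a quasiaffine
scheme.
\end{enumerate}
\end{theorem}

\proof
By Lemma \ref{supply}, there is a finite affine covering
$U_i=\bar X-\Supp(H_i)$ of $X$ with $H_i$ effective and birationally
ample. Apply Proposition \ref{bundle} to $H_i$. The finite set $T$ lies in
$\Supp(H_i)$. The canonical section of $\O(mH_i)$ gives a section
$\sigma_i$ of $\shV_i$ over $X-T$, which extends to $X$ by normality. Its
zero locus is closed and agrees with $\Supp(H_i)$ on $X-T$. So its
nonvanishing locus is $U_i$, which proves (1).

Let $\shI_i\subset\O_X$ be the image of the map
$\shV_i\simeq\shV_i^\vee\ra\O_X$ dual to $\sigma_i$. Any section over
$U_i$ of a coherent sheaf $\shF$ comes from a homomorphism
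$\shI_i^e\ra\shF$ for some $e$ (\cite{EGAI} Prop.\ 6.9.17), and $\shI_i^e$
is a quotient of $\shV_i^{\otimes e}$. This gives (2).

On $W$, each $\sigma_i$ becomes a pair of global functions. The
nonvanishing locus of either function is a principal open subset of the
affine scheme $W\times_XU_i$. These loci cover $W$, so $\O_W$ is ample.
\qed

\section{Twisted bundles and ample families}
\label{families}

To construct Azumaya algebras on $X$, we shall first construct them on a
small modification. The latter has an ample family of line bundles, but
in general no ample line bundle. I know of no published reference for the
result needed, so I include a proof.

\begin{proposition}
\label{divisorial}
Let $X$ be an integral separated noetherian scheme with an ample family of
line bundles. Then $\Br(X)=\Br'(X)$.
\end{proposition}

Fix $\alpha\in\Br'(X)$. We use $\alpha$-twisted sheaves as in
\cite{deJong} and \cite{Lieblich}. Recall that $\alpha\in\Br(X)$ if and
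only if there is a twisted vector bundle of positive rank, and that
$\shHom$ of two twisted sheaves is an ordinary sheaf. By Gabber's Theorem
\cite{Gabber}, such bundles exist on affine open subsets.

Choose a maximal open subset $V\subset X$ carrying a twisted bundle $\shG$
of positive rank, and suppose $V\neq X$. Let $\eta$ be a generic point of
$X-V$, and set
$$
S=\Spec(\O_{X,\eta}),\qquad S^\circ=S-\{\eta\}=S\times_XV.
$$
Choose a twisted bundle $\shE$ of rank $r>0$ on an affine neighborhood of
$\eta$. Let us call a twisted bundle on $S^\circ$ \emph{extendable} if it
is isomorphic to the restriction of a twisted bundle on $V$. It suffices
to show that some $\shE^{\oplus c}|_{S^\circ}$ with $c>0$ is extendable.
For then the isomorphism spreads out to $V\cap U$ for some open
neighborhood $U$ of $\eta$, and gluing contradicts the maximality of $V$.
From now on I omit restrictions to $S^\circ$ from the notation.

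The affine subsets $X_s$, where $s$ is a section of a line bundle $\shL$
with $s(\eta)\neq0$, form a neighborhood basis at $\eta$. For a coherent
sheaf $\shN$ on $V$, we have
$$
H^i(S^\circ,\shN)=\varinjlim_s H^i(V\cap X_s,\shN),\qquad
H^i(V\cap X_s,\shN)=\varinjlim_m H^i(V,\shN\otimes\shL^m).
$$
Line bundles on $X$ are trivial on $S$. So a homomorphism or an extension
class between two extendable bundles becomes defined over $V$, once we
tensor one of the bundles on $V$ with a suitable line bundle. In
particular, \emph{extensions of extendable bundles are extendable}.

Call a twisted bundle $\shA$ on $S^\circ$ \emph{stably extendable} if
$\shA\oplus\shG^{\oplus h}$ is extendable for some $h\geq0$.

\begin{lemma}
\label{two of three}
If two terms in a short exact sequence of twisted bundles on $S^\circ$ are
stably extendable, so is the third.
\end{lemma}

\proof
The case of the middle term follows from what we just saw. Dualizing
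replaces $(\alpha,\shG)$ by $(-\alpha,\shG^\vee)$ and interchanges the
other two cases. So consider an exact sequence
$$
0\lra\shA\lra\shF_1\stackrel{\varphi}{\lra}\shF_2\lra0
$$
with $\shF_1,\shF_2$ stably extendable. Adding copies of $\shG$, we may
assume that $\shF_1$, $\shF_2$ and $\varphi$ are defined over $V$,
although $\varphi$ need not be surjective there. Generating
$\shHom(\shG,\shF_2)$ by line bundles, we find a finite sum $\shM$ of line
bundles on $X$ and a surjection $\psi:\shG\otimes\shM\ra\shF_2$ over $V$.

The obstruction to lifting $\psi$ to $\shF_1$ over $S^\circ$ lies in
$H^1(S^\circ,\shHom(\shG\otimes\shM,\shA))$. This is a local cohomology
module, so the obstruction is annihilated by some power
$\mathfrak m_\eta^e$. Choose finitely many sections $t_j$ of line bundles
$\shL_j$ with $V=\bigcup X_{t_j}$. They vanish at $\eta$. Replace $\shM$
by $\bigoplus_j\shM\otimes\shL_j^{-e}$, and $\psi$ by $(t_j^e\psi)_j$. Now
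$\psi$ is still surjective over $V$, and lifts over $S^\circ$. Hence the
kernel of
$$
(\varphi,\psi):\shF_1\oplus(\shG\otimes\shM)\lra\shF_2
$$
is a twisted bundle on $V$ restricting to $\shA\oplus(\shG\otimes\shM)$.
Since $\shM$ is free on $S^\circ$, we are done.
\qed

\medskip
Next we use that $\alpha$ is torsion. Extracting roots in rational
$K$-theory for this purpose is a device from Gabber's work \cite{Gabber}.
We also need the extension theorem of Thomason and Trobaugh (\cite{TT}
Prop.\ 5.2.2): A perfect complex on an open subset of a noetherian scheme
extends, up to quasi-isomorphism, if and only if its class in $K_0$ does.

\begin{lemma}
\label{roots}
There is an integer $c>0$ such that $\shE^{\oplus c}$ is stably
extendable.
\end{lemma}

\proof
Let $p:B\ra V$ be the Brauer--Severi scheme of rank one quotients of
$\shG$, with tautological twisted line bundle $\shT$, and set
$B^\circ=B\times_VS^\circ$. Fix a trivialization of $n\alpha$ on $X$ for
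some $n>0$. Then $\shN=\shT^{-n}$ is an ordinary line bundle on $B$.
Likewise, $\shE^{\otimes n}$ is an ordinary vector bundle, hence free on
$S$. So the ordinary vector bundle $\shE'=p^*\shE\otimes\shT^{-1}$ on
$B^\circ$ satisfies $\shE'^{\otimes n}\simeq\shN^{\oplus r^n}$.

The scheme $B^\circ$ is connected, noetherian, of finite dimension, and
has an ample line bundle. So elements of rank zero in $K_0(B^\circ)$ are
nilpotent. Thus $[\shE']/r$ is a unipotent $n$-th root of $[\shN]$ in
$K_0(B^\circ)\otimes\QQ$. Such a root is unique, and given by a finite
binomial series in $[\shN]-1$. Consequently, some multiple $c[\shE']$ with
$c>0$ comes from $K_0(B)$. This remains true over $p^{-1}(V\cap U)$ for
some open neighborhood $U$ of $\eta$. Hence there is a perfect complex $P$
on $B$ restricting to $\shE'^{\oplus c}$.

Now $Rp_*(P\otimes\shT)$ is a twisted perfect complex on $V$, whose
restriction to $S^\circ$ is quasi-isomorphic to $\shE^{\oplus c}$. Each
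coherent twisted sheaf on $V$ is a quotient of some $\shG\otimes\shM$ as
above. Resolving and truncating, we represent our complex by a bounded
complex of twisted bundles on $V$. Over $S^\circ$ its cohomology is
locally free, so all cycles and boundaries are twisted bundles. Applying
Lemma \ref{two of three} from both ends, we see that the cycles and the
boundaries in degree zero are stably extendable. So is their quotient
$\shE^{\oplus c}$.
\qed

\medskip
It remains to get rid of the copies of $\shG$. We first dilute them, and
then cancel them.

\begin{lemma}
\label{dilution}
If $\shA$ is stably extendable, then $(\shA\oplus\shG)^{\oplus N}$ is
extendable for some $N>0$.
\end{lemma}

\proof
Let $\shF$ be a twisted bundle on $V$ restricting to
$\shA\oplus\shG^{\oplus h}$, with $h>0$. We may assume that the inclusion
of the second summand extends to a map $\iota_0:\shG^{\oplus h}\ra\shF$
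over $V$. Choose line bundles $\shL_1,\ldots,\shL_l$ on $X$ and maps
$\iota_j:\shG^{\oplus h}\ra\shF\otimes\shL_j$ that generate
$\shHom(\shG^{\oplus h},\shF)$ at each point of $V$. Set
$\shM=\O_X\oplus\shL_1\oplus\ldots\oplus\shL_l$. Multiplication with
$(\iota_0,\ldots,\iota_l)$ gives maps
$$
\Phi_d:\shG^{\oplus h}\otimes\Sym^{d-1}(\shM)\lra\shF\otimes\Sym^d(\shM).
$$
In a local basis $z_0,\ldots,z_l$ for the summands of $\shM$, this is
multiplication by the matrix $\sum\iota_jz_j$ of linear forms. At each
geometric point of $V$, some linear combination of the $\iota_j$ is
injective. So the matrix is injective over the polynomial ring. Hence
$\Phi_d$ is injective on all fibers, and its cokernel is a twisted bundle
on $V$.

Over $S^\circ$, compose $\Phi_d$ with the projection
$\shF\ra\shG^{\oplus h}$. We obtain multiplication by
$z_0+\sum_{j\geq1}u_jz_j$ for certain endomorphisms $u_j$ of
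$\shG^{\oplus h}$. This is monic in $z_0$. By division with remainder, it
identifies $\shG^{\oplus h}\otimes\Sym^{d-1}(\shM)$ with a complement of
the summand $\shR\subset\shG^{\oplus h}\otimes\Sym^d(\shM)$ spanned by the
monomials without $z_0$. So the cokernel of $\Phi_d$ restricts to
$$
(\shA\otimes\Sym^d(\shM))\oplus\shR\simeq
\shA^{\oplus N}\oplus\shG^{\oplus N'},\qquad
N=\binom{d+l}{l},\quad N'=\frac{hl}{d+l}\,N.
$$
For large $d$ we have $N'\leq N$. Add $N-N'$ copies of $\shG$.
\qed

\medskip
\noindent\emph{Proof of Proposition \ref{divisorial}.}
The scheme $S^\circ$ is quasiaffine, so $\shHom(\shE,\shG)$ and
$\shHom(\shG,\shE)$ are globally generated on it. This gives exact
sequences of twisted bundles
$$
0\ra\shA\ra\shE^{\oplus a}\ra\shG\ra0,\qquad
0\ra\shG\ra\shE^{\oplus a}\ra\shB\ra0,
$$
where we may take for $a$ a multiple of the integer $c$ from Lemma
\ref{roots}. By Lemma \ref{two of three}, both $\shA$ and $\shB$ are
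stably extendable. Summing $N$ copies of both sequences, we get
$$
0\lra(\shA\oplus\shG)^{\oplus N}\lra\shE^{\oplus 2aN}\lra
(\shG\oplus\shB)^{\oplus N}\lra0.
$$
By Lemma \ref{dilution}, the outer terms are extendable for sufficiently
divisible $N$. Hence the middle term is extendable, as desired.
\qed

\section{Elementary transformations near exceptional curves}
\label{descent}

We now turn to the Brauer group of a singular threefold.

\begin{theorem}
\label{equal}
If $X$ is an admissible Cohen--Macaulay threefold, then $\Br(X)=\Br'(X)$.
\end{theorem}

Together with Theorem \ref{covering} and Remark \ref{examples}, this gives
the first Theorem of the introduction. We begin by choosing a suitable
modification.

\begin{lemma}
\label{modification}
Let $X$ be an admissible threefold. There is a small modification
$f:X'\ra X$ and a birationally ample divisor $H$ such that $X'$ has an
ample family of line bundles, and $\O_{X'}(-H)$ is invertible and
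$f$-ample.
\end{lemma}

\proof
Take an affine covering $U_i=\bar X-\Supp(H_i)$, $1\leq i\leq n$ of $X$ as
in Lemma \ref{supply}. Define inductively
$$
X_0=X,\qquad X_i=\Proj\Bigl(\bigoplus_{m\geq0}\O_{X_{i-1}}(-mH_i)\Bigr),
$$
and set $X'=X_n$. After passing to multiples, all $H_i$ are Cartier on
$X'$. Set $H=\sum a_iH_i$ with $a_1\gg a_2\gg\ldots\gg a_n>0$. Then $H$ is
birationally ample, and $-H$ is $f$-ample.

The inclusion $f^{-1}(U_i)\subset X'$ is an affine morphism, so its
complement has pure codimension one. Therefore $f^{-1}(U_i)$ is the
nonvanishing locus of the canonical section $s_i$ of $\O_{X'}(H_i)$. On
this open subset $\O(-H)$ is ample, so it is covered by affine
nonvanishing loci of sections of powers of $\O(-H)$. Multiplied with high
powers of $s_i$, these sections extend to $X'$ without changing their
nonvanishing loci. Thus $X'$ has an ample family.
\qed

\medskip
The Koszul sequence in Proposition \ref{bundle} involves line bundles,
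which are not available in the twisted setting. The following substitute
builds a free sheaf out of twists of an arbitrary bundle. The idea is to
make two elementary transformations with the same cokernel.

\begin{lemma}
\label{local}
Let $X'\ra X$ be a small modification of a normal Cohen--Macaulay
threefold over an infinite field, $x\in X$ a closed point, and
$S'=X'\times_XS_x$. Let $\shM$ be an ample line bundle on $S'$, and $\shW$
a vector bundle on $S'$ of rank $r\geq2$ with trivial determinant. For all
$q\gg0$, there is an exact sequence on $S_x^\circ$
$$
0\lra\shW\otimes\shM^{-(r-1)q}\lra\O^{\oplus r^2}\lra
(\shW\otimes\shM^q)^{\oplus r-1}\lra0.
$$
\end{lemma}

\proof
Let $C\subset S'$ be the closed fiber. Note that a closed subscheme of
$S'$ meeting $C$ in a finite set is finite over $S_x$. Hence it is
semilocal, and vector bundles of constant rank on it are free.

Choose $j$ so that $\shW\otimes\shM^j$ is globally generated. Since
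$\dim(C)\leq1$, any $r-1$ general sections are independent along $C$, and
thus everywhere. The quotient is the line bundle $\shM^{jr}$. One more
general section maps to a section $u$ of $\shM^{jr}$ whose divisor $D$
meets $C$ in a finite set. Together they define a map
$$
\varphi:\O^{\oplus r}\lra\shW\otimes\shM^j,
$$
which locally is a diagonal matrix $(1,\ldots,1,u)$. So its cokernel is
isomorphic to $\O_D$. The adjugate
$\varphi':\shW\otimes\shM^{-(r-1)j}\ra\O^{\oplus r}$ locally is
$(u,\ldots,u,1)$, so its cokernel is isomorphic to $\O_D^{\oplus r-1}$.

Let $q$ be so large that $\shM^{q-j}$ is globally generated. Choose
sections $t_1,\ldots,t_{r-1}$ of it, with divisors $D_i$, such that
$D,D_1,\ldots,D_{r-1}$ meet $C$ in pairwise disjoint finite sets. Then
these divisors are pairwise disjoint. The cokernel of $t_i\varphi$ is
isomorphic to $\O_D\oplus\O_{D_i}^{\oplus r}$. Setting
$$
\shQ=\O_D^{\oplus r-1}\oplus\bigoplus_{i=1}^{r-1}\O_{D_i}^{\oplus r},
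$$
we obtain from the maps $\bigoplus t_i\varphi$ and
$t_1\cdots t_{r-1}\varphi'$ two exact sequences
\begin{gather*}
0\lra\O^{\oplus r(r-1)}\lra(\shW\otimes\shM^q)^{\oplus r-1}\lra\shQ\lra0,\\
0\lra\shW\otimes\shM^{-(r-1)q}\lra\O^{\oplus r}\lra\shQ\lra0.
\end{gather*}
Let $\shP$ be the fiber product of the two middle terms over $\shQ$. It is
an extension of $(\shW\otimes\shM^q)^{\oplus r-1}$ by
$\shW\otimes\shM^{-(r-1)q}$. It is also an extension of $\O^{\oplus r}$ by
$\O^{\oplus r(r-1)}$. The second extension splits over $S_x^\circ$,
because $H^1(S^\circ_x,\O)=H^2_x(S_x,\O)$ vanishes for a local ring of
depth three. So $\shP$ is free of rank $r^2$ over $S_x^\circ$.
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{equal}.}
Choose $f:X'\ra X$ and $H$ as in Lemma \ref{modification}, and fix
$\alpha\in\Br'(X)$. A class lies in the Brauer group as soon as it does so
on a finite flat covering (\cite{Gabber} Chap.\ II Lemma 4). Hence we may
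pass to the separable closure of $k$, and to a connected component of $X$.
This preserves normality, the Cohen--Macaulay property, and the
conclusions of Lemma \ref{modification}, which is all we shall use.

By Proposition \ref{divisorial}, there is an $f^*(\alpha)$-twisted bundle
$\shW$ of rank $r\geq2$ on $X'$. Passing to a sum of copies, we may assume
that $r\alpha=0$. Fix a trivialization of $r\alpha$ on $X$, such that
$\det(\shW)$ becomes an ordinary line bundle $\shL$. Replacing $\shW$ by
$\shW\otimes(\shL^{-1}\oplus\O^{\oplus r-1})$, and $r$ by $r^2$, we may
assume that the determinant is trivial.

Let $T\subset X$ be the finite set over which $f$ is not an isomorphism,
and identify $X-T$ with its preimage. For $x\in T$, the scheme $S_x$ is
strictly local, so it carries a twisted line bundle $\shT_x$. The ordinary
vector bundle $\shW\otimes\shT_x^{-1}$ on $X'\times_XS_x$ has trivial
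determinant, since $\shT_x^r$ is an ordinary line bundle on a local
scheme. Apply Lemma \ref{local} to it, with $\shM=\O(-H)$. For all
$q\gg0$, we get exact sequences of twisted bundles on $S_x^\circ$
$$
0\lra\shW((r-1)qH)\lra\shT_x^{\oplus r^2}\lra\shW(-qH)^{\oplus r-1}\lra0.
$$
Their classes lie in $H^1(S_x^\circ,\shN(rqH))$, where
$\shN=\shEnd(\shW)^{\oplus r-1}$ is an ordinary vector bundle on $X-T$
that does not depend on $q$. By Proposition \ref{globalize}, these classes
come from a single class on $X-T$ for $q\gg0$. The corresponding extension
is a twisted bundle $\shF$ on $X-T$ that restricts to
$\shT_x^{\oplus r^2}$ on each $S_x^\circ$. As in the proof of Proposition
\ref{bundle}, its direct image on $X$ is locally free. Thus
$\alpha\in\Br(X)$.
\qed

\begin{remark}
Tensoring this twisted bundle with the bundles from Theorem
\ref{covering}, we see that each coherent $\alpha$-twisted sheaf on $X$ is
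a quotient of a twisted vector bundle.
\end{remark}

\section{Rank two bundles on algebraic spaces}

Perling and Schr\"oer \cite{PS} asked for proper schemes of dimension
$n\geq3$ on which all vector bundles of rank less than $n$ are free. There
is no such example among log terminal threefolds, even if we allow
algebraic spaces.

\begin{theorem}
\label{spaces}
Let $X$ be a proper normal integral algebraic space of dimension three
over a field, all of whose divisorial algebras are of finite type. Then
there are infinitely many isomorphism classes of rank two vector bundles
on $X$ with trivial determinant.
\end{theorem}

\proof
Chow's Lemma for algebraic spaces (\cite{Knutson} Chap.\ IV Thm.\ 3.1)
gives a birational morphism $g:Y\ra X$ from a projective threefold. By
normality, it is an isomorphism outside a closed subspace of dimension
$\leq1$. An ample line bundle $\shA$ on $Y$ defines a birationally ample
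divisor $H$ on $X=\bar X$.

The proofs of Lemma \ref{H2} and of Propositions \ref{globalize} and
\ref{bundle} apply to $X$. Indeed, in the first we may use an affine
\'etale covering, and the other two involve only the henselian local rings
at closed points. So for all sufficiently large and divisible $m$ there is
a rank two bundle $\shV_m$ with trivial determinant containing $\O_X(mH)$.
Consequently,
$$
h^0(X,\shV_m)\geq h^0(X,\O_X(mH))\geq h^0(Y,\shA^m),
$$
and these numbers are unbounded.
\qed

\medskip
Finite generation can be checked on an \'etale covering. Hence Remark
\ref{examples} and Theorem \ref{spaces} give the second Theorem of the
introduction.

\begin{remark}
Payne \cite{Payne} found a proper toric threefold on which all toric
vector bundles of rank at most three are trivial. So the bundles
constructed here cannot, in general, be made equivariant.
\end{remark}

\begin{question}
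Affine open neighborhoods enter through Lemma \ref{supply}. Do log
terminal algebraic spaces of dimension three have enough vector bundles of
rank two to generate all coherent sheaves by tensor products?
\end{question}

\end{document}
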